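# The Γ-closure of high-contrast Griffith and Mumford–Shah energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all the energies that arise as Γ-limits of brittle composites. Let $F\ge0$ be lower semicontinuous, invariant under rigid motions, and zero at the origin. In linearised elasticity with non-interpenetrating cracks, in any dimension $n\ge2$, $F$ is such a limit if and only if $s\mapsto F(\sqrt s\,u)$ is concave and $F(u\cos\vartheta+v\sin\vartheta)\le F(u)+F(v)$ for $0\le\vartheta\le\pi/2$. Two phases suffice. We also determine the closure when the non-interpenetration constraint is dropped, and the closure of the Mumford–Shah energies for $n\ge3$; in these two cases it is enough to vary the toughness. As a consequence we classify the cohesive laws and the bulk laws that a brittle microstructure can produce.

## 1. Introduction

We ask which macroscopic models can be generated by mixing materials that are linearly elastic and perfectly brittle. For two phases filling a domain $\Omega\subset\mathbb R^n$, the energy of a displacement $u$ is

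$$H(u)=A\int_{P}W(e(u))\,dx+\alpha\int_{\Omega\setminus P}W(e(u))\,dx+B\,\mathcal H^{n-1}(J_u\cap P)+\beta\,\mathcal H^{n-1}(J_u\setminus P).\tag{1.1}$$

Here $e(u)$ is the strain, $J_u$ is the crack, and $W$ is a fixed positive definite quadratic form. The open set $P$ is the strong phase, and its complement consists of weak inclusions and weak interfaces. The constants $A,\alpha,B,\beta$ are positive.

At bounded contrast, the volume and surface terms of Mumford–Shah-type energies homogenize separately [BDV, CDSZ]. At high contrast they can interact. Microcracks can produce damage [Sc1, Sc2], and unbreakable fibres can produce a cohesive law [DMZ]. Soft inclusions give a surface density that depends on the crack opening [BLZ, Bar]. Pellet, Scardia and Zeppieri [PSZ] showed that inclusions of small toughness give a volume density that is not quadratic. Each of these works treats a particular geometry. Here we characterise the set of all possible limits.

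### 1.1. Non-interpenetrating cracks

Suppose that cracks satisfy $[u]\cdot\nu_u\ge0$. Theorem 3.1 says that, apart from lower semicontinuity, $F(0)=0$ and invariance under rigid motions, a limit $F$ is subject to exactly two restrictions:

$$s\mapsto F(\sqrt s\,u)\ \text{ is concave},\qquad F(u\cos\vartheta+v\sin\vartheta)\le F(u)+F(v)\quad(0\le\vartheta\le\tfrac\pi2).$$

The first means that the secant stiffness $t^{-1}\frac{d}{dt}F(tu)$ does not increase with $t$. The second records that two crack patterns can be superposed. We assume no locality, convexity or growth condition.

### 1.2. Unconstrained cracks and anti-plane shear

Without the constraint the closure is strictly smaller. It is described by a family of inequalities, indexed by the random maps that contract both the Euclidean and the Hamming distance (Theorem 3.3). Linear maps describe elasticity, and nonlinear maps describe anti-plane shear. In both models one can take $\alpha=A$ in (1.1). Thus, for $n\ge3$, the functionals of [PSZ], with free geometry and free units of energy and displacement, already generate every limit of heterogeneous Mumford–Shah energies.

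### 1.3. The surface and volume energies

Consider a lower semicontinuous energy $\int f(e(u))\,dx+\int_{J_u}g([u],\nu_u)\,d\mathcal H^{n-1}$ with $f$ convex. By Theorem 7.1, it is a limit of composites with non-interpenetrating cracks if and only if $f$ and $g$ have non-increasing secant stiffness along rays. The limits include the relaxed Barenblatt energy for every concave cohesive law, Hencky plasticity for every convex elastic domain, and relaxed brittle damage.

### 1.4. Comparison with previous work

The closest results are those of Camar-Eddine and Seppecher, who found the closure of the diffusion functionals [CES1] and of the linear elasticity functionals [CES2] in three dimensions. All the energies there are quadratic. We know of no earlier closure theorem for high-contrast fracture energies.

We follow their strategy of passing through finite networks. The linkage of Lemma 6.1 and the treatment of planar crossings are variants of the synthesis of spring networks in [CES2, MS, GMO]. The separation argument in Section 6 adapts a method for valued constraint problems [CCCJZ], and is similar in spirit to Kwapień's description of subspaces of quotients of $L^p$ [Kw]. Writing a softening law as a sum of brittle springs is the classical fibre-bundle idea [Dan].

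Our geometries are not periodic, and the constants in (1.1) degenerate along the approximating sequence. The results are static, so they do not describe the effects of irreversibility studied in [Bar]. For anti-plane shear with $n=2$ we prove only that our conditions are necessary.

### 1.5. Structure of the paper

Section 2 contains notation and two lemmas, and Section 3 the main statements. Necessity is proved in Section 4. In Section 5 we approximate finite frames of rigid bodies by composites, and in Section 6 we build the frames needed for sufficiency. Section 7 treats local energies.

## 2. Notation and preliminaries

### 2.1. Notation

Throughout, $n\ge2$ and $\Omega\subset\mathbb R^n$ is a bounded connected Lipschitz domain. For $m\in\{1,n\}$, let $L^0$ be the space of measurable maps $\Omega\to\mathbb R^m$, with the distance

$$d(u,v):=\int_\Omega|u-v|\wedge1\,dx .$$

This is a separable metric space, and $d$ induces convergence in measure. Lower semicontinuity and Γ-convergence [DM1] always refer to $d$.

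- If $m=n$, we set $\mathcal V:=GSBD^2(\Omega)$ (see [DM2]). Then $e(u)\in\mathbb M:=\mathbb R^{n\times n}_{\rm sym}$ is the approximate symmetric gradient, and $\mathcal R$ is the space of infinitesimal rigid motions. For a unit vector $\xi$, a vector $z$ and $\Xi\in\mathbb M$, we write $\langle z\rangle_\xi:=z\cdot\xi$ and $\langle\Xi\rangle_\xi:=\Xi\xi\cdot\xi$.
- If $m=1$, we set $\mathcal V:=GSBV^2(\Omega)$ (see [AFP]), $e(u):=\nabla u\in\mathbb M:=\mathbb R^n$ and $\mathcal R:=\mathbb R$. We write $\langle z\rangle_\xi:=z$ and $\langle\Xi\rangle_\xi:=\Xi\cdot\xi$.

In both cases $\mathcal V$ is a vector space, whose elements satisfy $e(u)\in L^2$ and $\mathcal H^{n-1}(J_u)<\infty$. For $r\in\mathcal R$, the function $\langle r\rangle_\xi$ is constant on lines parallel to $\xi$.

We use the slicing theorem ([AFP, Section 3.11], [DM2, Theorems 8.1 and 9.1]). Let $u\in\mathcal V$. On almost every line parallel to $\xi$, the function $\langle u\rangle_\xi$ is in $SBV_{\rm loc}$ and has approximate derivative $\langle e(u)\rangle_\xi$. It jumps only at points of $J_u$, by the amount $\langle[u]\rangle_\xi$ if the normal is oriented so that $\nu_u\cdot\xi\ge0$.

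### 2.2. Displacements with small energy

Set $\mathcal G(u,D):=\int_D|e(u)|^2dx+\mathcal H^{n-1}(J_u\cap D)$.

**Lemma 2.1.** *Let $D\subset\Omega$ be open and connected, and let $\mathcal G(u_\delta,D)\to0$. Then there are $r_\delta\in\mathcal R$ such that $u_\delta-r_\delta\to0$ in measure in $D$.*

*Proof.* Let first $D$ be a ball. For $m=n$, the Poincaré–Korn inequality of [CCS] gives $r_\delta$ and sets $E_\delta$ with

$$|E_\delta|\le c\,\mathcal H^{n-1}(J_{u_\delta}\cap D)^{\frac n{n-1}},\qquad\|u_\delta-r_\delta\|_{L^2(D\setminus E_\delta)}\le c\|e(u_\delta)\|_{L^2(D)} .$$

For $m=1$, let $r_\delta$ be a median and apply the Poincaré inequality in $BV$ to the truncation of $u_\delta-r_\delta$ at level $1$.

For two overlapping balls, the difference of the rigid motions tends to zero in measure on the overlap, hence locally uniformly. The general case follows by connectedness. ∎

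The next lemma transfers this information to a very thin box.

**Lemma 2.2.** *Let $D\subset\Omega$ be open and convex, and let $I\subset D$ be a compact segment. Let $Z_\delta$ be a box with axis $I$ whose cross-section is an $(n-1)$-cube of side $\kappa\delta$, with $\kappa>0$ fixed. If $v_\delta\to0$ in measure in $D$ and $\mathcal G(v_\delta,D)\le C\delta^{n-1}$, then*

$$\frac1{|Z_\delta|}\int_{Z_\delta}|v_\delta|\wedge1\,dx\to0\qquad\text{as }\delta\to0 .$$

*Proof.* Choose $\rho>0$ with $Z_\delta+B_\rho\subset D$ for small $\delta$. Fix a unit vector $\zeta$ not parallel to $I$. For $y\in\zeta^\perp$, let $o_\delta(y)$ be the minimum of $1$ and the essential oscillation of $\langle v_\delta\rangle_\zeta$ on $D\cap(y+\mathbb R\zeta)$. By slicing, $\int o_\delta^2\,dy\le C\delta^{n-1}$. Each such line meets $Z_\delta$ in a segment of length at most $C_\zeta\delta$. Hence

$$\frac1{|Z_\delta|}\int_{Z_\delta}\int_0^\rho\big(|\langle v_\delta(x)-v_\delta(x+t\zeta)\rangle_\zeta|\wedge1\big)^2dt\,dx\le C'_\zeta\,\delta .$$

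By dominated convergence in $\zeta$,

$$\frac1{|Z_\delta|}\int_{Z_\delta}\int_{B_\rho}|\langle v_\delta(x)-v_\delta(x+h)\rangle_{h/|h|}|\wedge1\,dh\,dx\to0 .$$

The term $v_\delta(x+h)$ can be deleted, because $\int_{B_\rho}|v_\delta(x+h)|\wedge1\,dh\to0$ uniformly in $x$. Finally, $\int_{B_\rho}|\langle z\rangle_{h/|h|}|\wedge1\,dh\ge c\,(|z|\wedge1)$ for all $z\in\mathbb R^m$. ∎

## 3. Setting of the problem and statement of the main results

We consider three models, each with its set $\mathcal D$ of displacements.

- **(NI)** Elasticity with non-interpenetration: $m=n$ and $\mathcal D=\{u\in\mathcal V:[u]\cdot\nu_u\ge0\ \ \mathcal H^{n-1}\text{-a.e. on }J_u\}$.
- **(LE)** Elasticity without the constraint: $m=n$ and $\mathcal D=\mathcal V$.
- **(AP)** Anti-plane shear: $m=1$ and $\mathcal D=\mathcal V$.

A *brittle energy* is a functional equal to

$$\int_\Omega q(x,e(u))\,dx+\int_{J_u}b(x,\nu_u)\,d\mathcal H^{n-1}$$

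on $\mathcal D$, and to $+\infty$ elsewhere in $L^0$. Here $q,b\ge0$ are Borel functions, $q(x,\cdot)$ is a quadratic form, and $b(x,\cdot)$ is even.

Fix a positive definite quadratic form $W$ on $\mathbb M$. A *two-phase energy* is a brittle energy of the form (1.1), with $P\subset\Omega$ open and $\mathcal H^{n-1}(\partial P)<\infty$.

### 3.1. The closure theorems

For $F:L^0\to[0,+\infty]$ we introduce the following conditions.

- **(H0)** $F$ is lower semicontinuous, $F(0)=0$, and $F(u+r)=F(u)$ for all $r\in\mathcal R$.
- **(H1)** For every $u$, the function $s\mapsto F(\sqrt s\,u)$ is concave on $[0,\infty)$. It may be $+\infty$ for all $s>0$.
- **(H2)** $F(u\cos\vartheta+v\sin\vartheta)\le F(u)+F(v)$ for all $u,v$ and all $\vartheta\in[0,\pi/2]$.

**Theorem 3.1.** *In model (NI), with $n\ge2$, the following are equivalent:*

1. *$F$ is the Γ-limit of a sequence of brittle energies;*
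2. *$F$ is the Γ-limit of a sequence of two-phase energies;*
3. *$F$ satisfies (H0), (H1) and (H2).*

**Definition 3.2.** Let $k\in\mathbb N$ and $w\in[0,\infty)^k$. A *$w$-contraction* consists of a finite measure space $(X,\mu)$ and a jointly measurable family of Borel maps $\Phi_\omega:\mathbb R^k\to\mathbb R$, $\omega\in X$, such that for all $s,t\in\mathbb R^k$

$$\int_X|\Phi_\omega(s)-\Phi_\omega(t)|^2d\mu\le\sum_iw_i|s_i-t_i|^2,\qquad\mu\{\omega:\Phi_\omega(s)\ne\Phi_\omega(t)\}\le\sum_{i:\,s_i\ne t_i}w_i .\tag{3.1}$$

It is *linear* if $\Phi_\omega(s)=\sum_i\lambda_i(\omega)s_i$. A linear contraction acts on $k$-tuples in any vector space.

Consider the inequality

$$\int_XF\big(\Phi_\omega(u_1,\dots,u_k)\big)\,d\mu\le\sum_iw_iF(u_i)\qquad\text{whenever all }F(u_i)<\infty.\tag{3.2}$$

- **(H3)** Inequality (3.2) holds for all $k$, $w$ and all linear $w$-contractions.
- **(H4)** (For $m=1$.) Inequality (3.2) holds for all $k$, $w$ and all $w$-contractions.

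**Theorem 3.3.** *In model (LE) with $n\ge2$, and in model (AP) with $n\ge3$, the following are equivalent:*

1. *$F$ is the Γ-limit of a sequence of brittle energies;*
2. *$F$ is the Γ-limit of a sequence of two-phase energies with $\alpha=A$;*
3. *$F$ satisfies (H0) and (H3) in model (LE), respectively (H0) and (H4) in model (AP).*

A functional as in Theorem 3.1 or Theorem 3.3 is called *attainable* in the corresponding model.

### 3.2. Convergence of minimisation problems

For $L>0$ set

$$F^L(u):=\inf_v\{F(v)+L\,d(u,v)\}.$$

Under (H0), $F^L$ is $L$-Lipschitz, $\mathcal R$-invariant and bounded by $L|\Omega|$, and it increases to $F$ as $L\to\infty$. The two-phase energies $H_k$ that we construct satisfy the global bound

$$H_k\ge F^k-1/k\quad\text{on }L^0 .\tag{3.3}$$

This bound takes the place of equicoerciveness.

**Proposition 3.4.** *Let $(H_k)$ Γ-converge to $F$ and satisfy (3.3), and let $G:L^0\to\mathbb R$ be bounded and uniformly continuous. Then $\inf(H_k+G)\to\inf(F+G)$. Moreover, every asymptotically minimising sequence for $H_k+G$ is at vanishing distance from a minimising sequence for $F+G$.*

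*Proof.* Recovery sequences give $\limsup_k\inf(H_k+G)\le\inf(F+G)$. If $\sup_kH_k(v_k)<\infty$, then (3.3) provides $\tilde v_k$ with $F(\tilde v_k)+k\,d(v_k,\tilde v_k)\le H_k(v_k)+2/k$. Hence $d(v_k,\tilde v_k)\to0$ and $(F+G)(\tilde v_k)\le(H_k+G)(v_k)+o(1)$. ∎

## 4. Necessary conditions

Conditions (H1)–(H3) make sense for Borel functions on $\mathbb M$ or $\mathbb R^m$ as well. We call $\varphi:\mathbb R\to[0,+\infty]$ a *softening law* if it is even, vanishes at $0$, and satisfies (H1).

Every softening law is an increasing limit of finite sums of functions $\min\{at^2,b\}$. To see this, interpolate the concave function $\varphi(\sqrt s)$ on finer and finer dyadic grids of $[0,j]$, and extend by a constant. If $\varphi$ is infinite, use $\min\{jt^2,j\}$.

**Lemma 4.1.** *For every softening law $\varphi$ and every $w$-contraction,*

$$\int_X\varphi\big(\Phi_\omega(s)-\Phi_\omega(t)\big)\,d\mu\le\sum_iw_i\,\varphi(s_i-t_i).$$

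*Proof.* It suffices to take $\varphi(t)=\min\{at^2,b\}$. Put $s'_i=t_i$ if $a(s_i-t_i)^2\le b$, and $s'_i=s_i$ otherwise. The integrand is at most

$$a|\Phi_\omega(s)-\Phi_\omega(s')|^2+b\,\chi_{\{\Phi_\omega(s')\ne\Phi_\omega(t)\}},$$

and (3.1) applies. ∎

**Lemma 4.2.** *Let $f$ take values in $[0,+\infty]$, with $f(0)=0$.*

- *(a) If $f=\varphi(\sqrt q)$, with $\varphi$ a softening law and $q\ge0$ a quadratic form, then (H1)–(H3) hold.*
- *(b) If $f$ is subadditive and satisfies (H1), then (H2) holds. If $f$ is also even, then (H3) holds.*
- *(c) If $f$ is convex and satisfies (H1), then (H2) holds.*
- *(d) If $f$ satisfies (H3), then it is even and satisfies (H1), (H2) and*

$$f(u+v)+f(u-v)\le2f(u)+2f(v).\tag{4.1}$$

*Proof.* (d) Take $\mu$ a probability and all $w_i=1$. Evenness follows from $\lambda=-1$, and (H2) from $\lambda=(\cos\vartheta,\sin\vartheta)$. For (H1), let $\lambda$ equal $\sqrt{s_1}$ and $\sqrt{s_2}$ with probabilities $\theta$ and $1-\theta$, where $\theta s_1+(1-\theta)s_2=1$. For (4.1), let $\lambda=(1,\pm1)$ with equal probabilities.

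(a) By (d) it suffices to prove (H3), and we may take $f=\min\{q,b\}$. The form $q$ satisfies (H3), being a sum of squares of linear forms. With $I=\{i:q(u_i)\le b\}$,

$$f\Big(\sum_i\lambda_iu_i\Big)\le q\Big(\sum_{i\in I}\lambda_iu_i\Big)+b\sum_{i\notin I}\chi_{\{\lambda_i\ne0\}} .$$

Now integrate, using $\mu\{\lambda_i\ne0\}\le w_i$.

(b) By (H1), $f$ is non-decreasing along rays, and (H2) follows. If $f$ is even, then $t\mapsto f(tu_i)$ is a softening law, so Lemma 4.1 gives $\int f(\lambda_iu_i)\,d\mu\le w_if(u_i)$. Sum over $i$.

(c) By (H1), $f(tu)\le t^2f(u)$ for $t\ge1$. For $a,b>0$ with $a^2+b^2=1$, we get $f(au+bv)\le a^2f(u/a)+b^2f(v/b)\le f(u)+f(v)$. ∎

Applying Lemma 4.1, or Lemma 4.2(b), to $|\cdot|\wedge1$ gives

$$\int_Xd\big(\Phi_\omega(u_1,\dots,u_k),\Phi_\omega(v_1,\dots,v_k)\big)\,d\mu\le\sum_iw_i\,d(u_i,v_i)\tag{4.2}$$

whenever $m=1$ or $\Phi$ is linear.

A *local energy* is a functional equal to

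$$E(u)=\int_\Omega f(x,e(u))\,dx+\int_{J_u}g(x,[u],\nu_u)\,d\mathcal H^{n-1}\tag{4.3}$$

on $\mathcal V$, and to $+\infty$ elsewhere. The densities are Borel with values in $[0,+\infty]$, and satisfy $f(x,0)=g(x,0,\nu)=0$ and $g(x,-z,-\nu)=g(x,z,\nu)$.

**Proposition 4.3.** *Let $F$ be the Γ-limit of local energies $E_j$ with densities $f_j,g_j$. Then $F$ satisfies (H0). Moreover:*

- *(i) if all $f_j(x,\cdot)$ and $g_j(x,\cdot,\nu)$ satisfy (H1) and (H2), so does $F$;*
- *(ii) if they all satisfy (H3), so does $F$, and for $m=1$ it also satisfies (H4).*

*Proof.* Condition (H0) is clear.

*Step 1: (H1)–(H3).* The strain and the jump depend linearly on $u$, so these conditions pass from the densities to $E_j$. Condition (H2) passes to the limit by using recovery sequences for $u$ and $v$. The same holds for (H3), by Fatou's lemma. For (H1), let $s=\theta s_1+(1-\theta)s_2>0$ with $0<\theta<1$, and let $\sqrt s\,u^j$ be a recovery sequence for $\sqrt s\,u$. Take the lower limit in

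$$E_j(\sqrt s\,u^j)\ge\theta E_j(\sqrt{s_1}\,u^j)+(1-\theta)E_j(\sqrt{s_2}\,u^j).$$

*Step 2: derivatives of a contraction.* Let $m=1$ and let $\Phi$ be a $w$-contraction. Its difference quotients are bounded in $L^2(X\times B_R)$ for every $R$. Hence $\Phi_\omega\in H^1_{\rm loc}(\mathbb R^k)$ for a.e. $\omega$, and the quotients converge in $L^2(X\times B_R)$ to the directional derivatives. Pass to a.e. convergent subsequences in each rational direction, and apply Fatou's lemma to (3.1). This shows that, for a.e. $s$, the coefficients $\lambda(\omega)=D\Phi_\omega(s)$ define a linear $w$-contraction.

*Step 3: a chain rule.* Let $u=(u_1,\dots,u_k)$ with $u_i\in\mathcal V\cap L^\infty$, and let $\psi\in H^1_{\rm loc}(\mathbb R^k)$ be Borel. We claim that, for a.e. $z\in\mathbb R^k$, $\psi(u+z)\in\mathcal V$ and

$$D(\psi(u+z))=D\psi(u+z)\nabla u\,\mathcal L^n+\big(\psi(u^++z)-\psi(u^-+z)\big)\nu_u\,\mathcal H^{n-1}\llcorner J_u .$$

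For smooth $\psi$ this is the usual chain rule. In general, mollify $\psi$. By Fubini's theorem, the composition and the two densities converge in $L^2(B_R\times\Omega)$, respectively $L^2(B_R\times J_u)$. This proves the claim.

Apply the claim to $\psi=\Phi_\omega$. Use Step 2 and (H3) for the volume term, and Lemmas 4.1 and 4.2(d) for the surface term. For every $\rho>0$ we obtain

$$\frac1{|B_\rho|}\int_{B_\rho}\int_XE_j\big(\Phi_\omega(u+z)\big)\,d\mu\,dz\le\sum_iw_iE_j(u_i).\tag{4.4}$$

*Step 4: (H4).* Let $u_i^j\to u_i$ be recovery sequences. Truncation does not increase $E_j$, so we may assume that each $u^j_i$ is bounded. By (4.4) there are $z_j\to0$ with

$$\int_XE_j(\Phi_\omega(u^j+z_j))\,d\mu\le\sum_iw_iE_j(u^j_i).$$

By (4.2), along a subsequence, $\Phi_\omega(u^j+z_j)\to\Phi_\omega(u)$ in $L^0$ for a.e. $\omega$. Fatou's lemma gives (3.2). ∎

A brittle energy is a local energy with quadratic volume density. Its surface density is $b(x,\nu)\chi_{\{z\ne0\}}$, changed to $+\infty$ on $\{z\cdot\nu<0\}$ in model (NI). Hence Lemma 4.2(a),(b) and Proposition 4.3 prove the implication 1 ⇒ 3 in both theorems, for every $n\ge2$. The implication 2 ⇒ 1 is trivial.

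## 5. Approximation of frames by composites

In Sections 5 and 6 we assume $n\ge3$ in model (AP). Let $T_1,\dots,T_N\subset\Omega$ be disjoint closed cubes with union $T$, and let $U\subset\subset\Omega\setminus T$ be an open ball.

**Definition 5.1.** A *frame* consists of a finite set of *bodies*, which includes the indices $1,\dots,N$, and a finite set of *bars*. A bar $\gamma$ is specified by two bodies $\gamma^\pm$, a point $x_\gamma\in U$ and a unit vector $\xi_\gamma$. A *motion* $r$ assigns an element $r_j\in\mathcal R$ to each body $j$. The *elongation* of $\gamma$ is

$$t_\gamma(r):=\langle r_{\gamma^+}(x_\gamma)-r_{\gamma^-}(x_\gamma)\rangle_{\xi_\gamma}.$$

Each bar is *rigid*, or *brittle* with parameters $a_\gamma,b_\gamma>0$, or (in model (NI) only) a *contact*. A motion is *admissible* if $t_\gamma=0$ on rigid bars and $t_\gamma\ge0$ on contacts. Its energy is

$$\mathcal N(r):=\sum_{\gamma\text{ brittle}}\min\{a_\gamma t_\gamma(r)^2,b_\gamma\}.$$

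A motion is *translational* if every $r_j$ is constant.

**Proposition 5.2.** *Let $M,\eta>0$, and let $z^1,\dots,z^k$ be admissible translational motions of a frame. In model (NI), assume that $t_\gamma(z^i)\ge0$ on all brittle bars. Then there is a two-phase energy $H$ with the following properties.*

- *(a) If $H(u)\le M$, there is an admissible motion $r$ with $\mathcal N(r)\le H(u)+\eta$ and $\sum_h\int_{T_h}|u-r_h|\wedge1\,dx\le\eta$.*
- *(b) For each $i$ there is $v_i$, equal to $z^i_h$ on each $T_h$, with $H(v_i)\le\mathcal N(z^i)+\eta$.*

*In models (LE) and (AP) one can take $\alpha=A$.*

We first place the frame inside $\Omega$. We call a frame *embedded* if:

- its bodies are disjoint connected compact sets $K_j\subset\Omega$, each a finite union of convex polytopes of any dimension, with $T_h\subset K_h$;
- each bar is a segment in $\Omega$ from $K_{\gamma^-}$ to $K_{\gamma^+}$, with direction $\xi_\gamma$ and midpoint $x_\gamma$ (no longer required to lie in $U$);
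- the relative interiors of these segments meet neither each other nor the bodies.

**Lemma 5.3.** *It is enough to prove Proposition 5.2 for embedded frames.*

*Proof.* The elongation does not change when $x_\gamma$ moves along the line $x_\gamma+\mathbb R\xi_\gamma$. Choose short disjoint segments in $U$ on these lines. Represent each body $h\in\{1,\dots,N\}$ by $T_h$, and the other bodies by distinct further points of $U$. These are finitely many disjoint compact convex sets, so their complement in $\Omega$ is connected. Join each endpoint of each segment to its body by a polygonal arc in this complement, and add the arc to the body.

If $n\ge3$, arcs in general position meet at most at common endpoints, and the frame is embedded.

If $n=m=2$, we may assume that the arcs have only finitely many transversal double crossings, away from their vertices. In suitable affine coordinates, a neighbourhood of a crossing is $[-1,1]^2$, with the two arcs on the axes. Delete the arcs from the open square. Attach to the four loose ends the segments $\{\pm1\}\times[-\frac12,\frac12]$ and $[-\frac12,\frac12]\times\{\pm1\}$. Join each pair of opposite segments by three disjoint segments, exactly two of which are parallel. The nine crossing points of these six segments become new bodies, and they cut the six segments into pieces that become rigid bars. The connected pieces of the old bodies are regarded as separate bodies. The resulting frame is embedded.

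Take an admissible motion of the new frame, and add up the constraints along each of the six segments. The motions of two opposite pieces then have equal components along three lines, exactly two of which are parallel. A planar rigid motion is determined by these three components. So all the pieces of an old body move together, and we obtain an admissible motion of the old frame with the same energy.

Conversely, an admissible translational motion of the old frame extends to the new one. Indeed, at each crossing point we need a translation with prescribed components in two independent directions. ∎

*Proof of Proposition 5.2.* We assume that the frame is embedded.

*Step 1: auxiliary bars.* Shorten each brittle bar to a small middle segment, adding the two remaining pieces to its bodies. At the new endpoints, add to the bodies two small $(n-1)$-cubes orthogonal to the bar. Join them by $n$ new segments parallel to the bar, through affinely independent points. We call these segments *guards*. They will bound the relative rotation of the two bodies.

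Guards receive the parameters $(a_\gamma,b_\gamma)=(\eta',3M)$. Here $\eta'>0$ is so small that $\sum_{\rm guards}\eta't_\gamma(z^i)^2\le\eta/2$ for all $i$. Rigid bars receive the parameters $(\Lambda,3M)$, with $\Lambda$ large, to be fixed in Step 4. Brittle bars, guards and rigid bars are called *rods*, and for a rod we put $\phi_\gamma(t):=\min\{a_\gamma t^2,b_\gamma\}$.

*Step 2: the composite.* For every rod or contact, take an open cube $C_\gamma$ of side $2\rho$, centred at $x_\gamma$, with an axis along $\xi_\gamma$. Choose $\rho$ so small that the closed cubes are disjoint, lie in $\Omega$, and meet no body and no other bar. In $C_\gamma$ we use coordinates $x=x_\gamma+s\xi_\gamma+y$, with $y\perp\xi_\gamma$, and we set $\Sigma_\gamma:=C_\gamma\cap\{s=0\}$. Define

$$Y_\gamma:=\min\{W(\Xi):\langle\Xi\rangle_{\xi_\gamma}=1\},\qquad l_\gamma:=A_0Y_\gamma b_\gamma/a_\gamma\ \text{ for rods},\qquad l_\gamma:=0\ \text{ for contacts},$$

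where $A_0>0$ is so small that all $l_\gamma<\rho$. Put $C_\gamma^\pm:=C_\gamma\cap\{\pm s>l_\gamma/2\}$.

Add to $K_j$ the parts of the adjacent bars that lie between $K_j$ and the cubes. Let $D_j$ be the union of a thin open neighbourhood of this set and of the boxes $C^\pm_\gamma$ with $\gamma^\pm=j$. If the neighbourhoods are thin enough, they are pairwise at positive distance, and their closures meet $\overline{C}_\gamma$ only near the centres of the appropriate end faces. Then the sets $D_j\subset\subset\Omega$ are open, connected and disjoint. Their closures touch only along the faces $\overline\Sigma_\gamma$ of contacts.

For a rod, let $S_{\gamma,\delta}\subset\xi_\gamma^\perp$ be an open $(n-1)$-cube centred at $0$, of area $b_\gamma\delta^{n-1}$. Set

$$P_\delta:=\bigcup_jD_j\ \cup\bigcup_{\gamma\text{ rod}}\{|s|\le l_\gamma/2,\ y\in S_{\gamma,\delta}\},\qquad A:=A_0\delta^{1-n},\qquad B:=\delta^{1-n}.$$

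The set $P_\delta$ is open. It is a finite union of bounded convex sets, so $\mathcal H^{n-1}(\partial P_\delta)<\infty$. The contact faces lie outside $P_\delta$. By construction,

$$A\,Y_\gamma|S_{\gamma,\delta}|=a_\gamma l_\gamma,\qquad B\,|S_{\gamma,\delta}|=b_\gamma .\tag{5.1}$$

Let $\widehat H_\delta(u,C)$ be the part of the energy (1.1) carried by $P_\delta\cap C$. It does not involve $\alpha$ or $\beta$.

*Step 3: lower bound in one cube.* Let $\delta\to0$ along a sequence, and let $u_\delta\in\mathcal D$ satisfy $\widehat H_\delta(u_\delta,\Omega)\le M$. Then $\mathcal G(u_\delta,D_j)\le C\delta^{n-1}$. Lemma 2.1 gives motions $r^\delta$ with $u_\delta-r^\delta_j\to0$ in measure in $D_j$. Fix $\gamma$, drop it from the notation where possible, and set

$$t^\delta(y):=\langle(r^\delta_{\gamma^+}-r^\delta_{\gamma^-})(x_\gamma+y)\rangle_\xi .$$

This function is affine in $y$, and $t^\delta(0)=t_\gamma(r^\delta)$.

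Suppose that $\gamma$ is a rod. We claim that

$$\widehat H_\delta(u_\delta,C_\gamma)\ge\frac1{|S_\delta|}\int_{S_\delta}\phi_\gamma(t^\delta(y))\,dy-o(1).\tag{5.2}$$

For small $\tau>0$, let $I^\pm:=\{s:\tau<\pm s-l/2<2\tau\}$, and consider the fibres $\{|s|<l/2+2\tau\}\times\{y\}$ with $y\in S_\delta$. They lie in $P_\delta$. The set of $y$ whose fibre meets $J_{u_\delta}$ has area at most $\mathcal H^{n-1}(J_{u_\delta}\cap P_\delta\cap C_\gamma)$. On the other fibres we use $W(\Xi)\ge Y\langle\Xi\rangle_\xi^2$, slicing and Jensen's inequality. By (5.1), for a.e. $s^\pm\in I^\pm$,

$$\widehat H_\delta(u_\delta,C_\gamma)\ge\frac l{l+4\tau}\,\frac1{|S_\delta|}\int_{S_\delta}\phi_\gamma\big(\langle u_\delta(s^+,y)-u_\delta(s^-,y)\rangle_\xi\big)\,dy .$$

Average over $s^\pm$. We have $|\phi_\gamma(t)-\phi_\gamma(t')|\le C(|t-t'|\wedge1)$. So Lemma 2.2, applied in $C^\pm_\gamma$ to the boxes $I^\pm\times S_\delta$, lets us replace $u_\delta$ by $r^\delta_{\gamma^\pm}$ with an error $o(1)$. Since $\phi_\gamma$ is bounded and $\tau$ is arbitrary, (5.2) follows.

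Suppose that $\gamma$ is a contact. Outside a set of $y$ of area $O(\delta^{n-1})$, the slice of $\langle u_\delta\rangle_\xi$ in $C_\gamma$ can jump only at $s=0$. This jump is non-negative, because $\nu_{u_\delta}=\pm\xi$ a.e. on $J_{u_\delta}\cap\Sigma_\gamma$. For these $y$ and a.e. $s^-<0<s^+$,

$$\langle u_\delta(s^+,y)-u_\delta(s^-,y)\rangle_\xi\ge-\int_{-\rho}^\rho|e(u_\delta)(s,y)|\,ds .$$

Hence the negative part of $t^\delta$ tends to zero in measure on $\Sigma_\gamma$. Since $2t^\delta(0)=t^\delta(y)+t^\delta(-y)$, we get

$$t_\gamma(r^\delta)\ge-o(1)\quad\text{for contacts}.\tag{5.3}$$

*Step 4: proof of (a).* For every $y$, at least one of $|t^\delta(y)|$ and $|t^\delta(-y)|$ is $\ge|t^\delta(0)|$. So the average in (5.2) is at least $\frac12\phi_\gamma(t_\gamma(r^\delta))$. When $b_\gamma=3M$, this gives

$$a_\gamma t_\gamma(r^\delta)^2\le2M+o(1)\quad\text{for guards and rigid bars}.\tag{5.4}$$

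For a brittle bar, the elongations of its guards are the values of $t^\delta$ at $n$ affinely independent points. By (5.4), $\nabla t^\delta$ is bounded. The average in (5.2) is therefore $\phi_\gamma(t_\gamma(r^\delta))+o(1)$. Summing over the brittle bars,

$$\mathcal N(r^\delta)\le\widehat H_\delta(u_\delta,\Omega)+o(1).$$

Hoffman's lemma [Hof] states that the distance from the solution set of a finite consistent system of linear equations and inequalities is at most a constant times the residual. By (5.3) and (5.4), $r^\delta$ is within $C\sqrt{M/\Lambda}+o(1)$ of an admissible motion, in the norm $\max_j\|r_j\|_{L^\infty(\Omega)}$. Both $C$ and the Lipschitz constant of $\mathcal N$ depend only on the frame. We can thus fix $\Lambda$ in Step 1 so that the two errors in (a) are at most $\eta/2+o(1)$.

The sequence $(u_\delta)$ was arbitrary. Hence (a) holds for all small $\delta$ with $\widehat H_\delta(\cdot,\Omega)$ in place of $H$, and therefore for $H$, whatever the values of $\alpha,\beta>0$.

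*Step 5: proof of (b).* Fix $z=z^i$ and put $v:=z_j$ in $D_j$. For a rod, write $z_{\gamma^+}-z_{\gamma^-}=t\xi+q$ with $q\perp\xi$. In $\{|s|\le l/2\}\times S_\delta$ set

$$v:=z_{\gamma^-}+\zeta(s)\,q-\zeta'(s)(q\cdot y)\,\xi+t\,\bar v(s,y),$$

where $\zeta$ is smooth, equal to $0$ near $-l/2$ and to $1$ near $l/2$. If $m=1$, we take $q=0$ and read the vector factor $\xi$ as $1$ in this step. The terms containing $q$ have total strain $-\zeta''(s)(q\cdot y)\,\xi\otimes\xi=O(\delta)$. There are two choices of $\bar v$.

- If the bar is brittle and $at^2>b$, we take $\bar v:=\chi_{\{s>0\}}\xi$ and call the rod *broken*. By (5.1), its energy is $b+o(1)$.
- Otherwise, let $\Xi$ be the minimiser defining $Y$. Since $\langle\Xi\rangle_\xi=1$, there is a linear map $V:\xi^\perp\to\mathbb R^m$ such that $s\xi+Vy$ has strain $\Xi$. We take $\bar v:=(s/l+\frac12)\xi+\theta_\delta(s)Vy/l$. Here $\theta_\delta$ is a cut-off function with compact support in $(-l/2,l/2)$, equal to $1$ for $|s|\le l/2-\sqrt\delta$, with $|\theta'_\delta|\le C/\sqrt\delta$. By (5.1), the energy of the rod is $at^2+o(1)$.

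Rigid bars have $t=0$. Hence $\widehat H_\delta(v,\Omega)\le\mathcal N(z)+\eta/2+o(1)$. Fix $\delta$ so small that (a) holds and the last error is below $\eta/4$ for every $i$. It remains to extend $v$ to $\Omega$.

In models (LE) and (AP), set $v:=0$ outside $P_\delta$. This costs at most $\beta\mathcal H^{n-1}(\partial P_\delta)$. So we take $\alpha=A$ and $\beta$ small.

In model (NI), consider each contact and each broken rod. Let $\psi_\gamma\ge0$ be a smooth cut-off function equal to $1$ near $\overline\Sigma_\gamma$. Choose its support so close to $\overline\Sigma_\gamma$ that $\{s=0\}\cap\operatorname{supp}\psi_\gamma\cap\overline P_\delta\subset\overline\Sigma_\gamma$. Let $c_\gamma$ be the constant jump of $v$ across $\Sigma_\gamma$, and put

$$v':=\sum_\gamma\psi_\gamma\,\chi_{\{s>0\}}\,c_\gamma .$$

Then $v-v'$ extends to a locally Lipschitz, hence Lipschitz, function on the compact set $\overline P_\delta$. Extend it to a Lipschitz function on $\Omega$ and add $v'$. The normal jumps of the resulting function are $\psi_\gamma\,c_\gamma\cdot\xi_\gamma=\psi_\gamma\,t_\gamma(z)\ge0$, so it belongs to $\mathcal D$. Its energy outside $P_\delta$ is at most $C_\delta(\alpha+\beta)$, and we take $\alpha$ and $\beta$ small. ∎

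## 6. Construction of the frames and proof of the closure theorems

For $\lambda\in\mathbb R^k$ and $p=(p_1,\dots,p_k)$ we write $\lambda\cdot p:=\sum_i\lambda_ip_i$. In elasticity, rigid bars can impose arbitrary linear relations.

**Lemma 6.1.** *Let $m=n$. Let $p_1,\dots,p_k\in L^0$ be constant on each $T_h$, let $\Theta\subset\mathbb R^k$ be finite, and let $x_0\in U$. There is a frame with only rigid bars, and with distinguished bodies $0$ and $j_\theta$ ($\theta\in\Theta$), such that:*

- *(i) every admissible motion satisfies, for some $\lambda\in\mathbb R^k$,*

$$r_h-r_0=\lambda\cdot p\ \text{ on each }T_h,\qquad(r_{j_\theta}-r_0)(x_0)\cdot e_1=\theta\cdot\lambda\ \text{ for all }\theta\in\Theta;$$

- *(ii) every $\lambda\in\mathbb R^k$ occurs for an admissible translational motion with $r_0=0$.*

*Proof.* Subtracting $r_0$, we may assume $r_0=0$. Start with the body $0$ and $k$ further unconstrained bodies. Let $\lambda_1,\dots,\lambda_k$ be the values of $r_j(x_0)\cdot e_1$ for these $k$ bodies.

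For $x\in U$ and $\xi\ne0$, say that a linear form $\ell(\lambda)$ is *displayed at $(x,\xi)$* if some body $j$ satisfies $r_j(x)\cdot\xi=\ell(\lambda)$ in all admissible motions. This property is unchanged when $x$ moves in the direction $\xi$. The body $0$ displays the zero form everywhere.

Suppose that $\ell$ and $\ell'$ are displayed at $(x,\xi)$ and $(x,\xi')$, with $\xi,\xi'$ linearly independent. Attach a new body to the two displaying bodies by rigid bars at $x$, in the directions $\xi$ and $\xi'$. The new body displays $c\ell+c'\ell'$ at $(x,c\xi+c'\xi')$, for all $(c,c')\ne0$. The two new constraints can always be met by a translation, so they do not restrict the earlier bodies.

Take $\ell'=0$, $c'=1$ and $\xi'=\zeta-c\xi$, where $\zeta$ is not parallel to $\xi$. This displays any multiple $c\ell$ at $(x,\zeta)$. By repeating this operation and moving along lines, we can display $c\ell$ at any pair in $U\times(\mathbb R^n\setminus\{0\})$. The choice $c=c'=1$ gives sums. So every linear form in $\lambda$ can be displayed at every pair. This provides the bodies $j_\theta$.

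Finally, choose finitely many pairs $(x_\iota,\xi_\iota)$, with $x_\iota\in U$, such that the values $r(x_\iota)\cdot\xi_\iota$ determine $r\in\mathcal R$. For each $h$ and $\iota$, attach the body $h$ by a rigid bar at $(x_\iota,\xi_\iota)$ to a body displaying $(\lambda\cdot p)|_{T_h}\cdot\xi_\iota$ there. The only solution of these constraints is the translation $r_h=(\lambda\cdot p)|_{T_h}$. ∎

We can now add, between the bodies $0$ and $j_\theta$, brittle bars or contacts whose elongation is $\theta\cdot\lambda$.

**Proposition 6.2.** *Let $F$ satisfy condition 3 of Theorem 3.1 or of Theorem 3.3. Let $L,\eta>0$, and let $u_1,\dots,u_k$ have finite energy $F$. Then there are cubes with $|\Omega\setminus T|\le\eta$, functions $p_i$ constant on each $T_h$ with $d(u_i,p_i)\le\eta$, and a frame, such that:*

- *(a) for every admissible motion $r$ there is $\hat u\in L^0$, equal to $r_h$ on each $T_h$, with $F^L(\hat u)\le\mathcal N(r)+\eta$;*
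- *(b) there are motions $z^1,\dots,z^k$ as in Proposition 5.2, with $z^i_h=p_i$ on $T_h$ and $\mathcal N(z^i)\le F(u_i)+\eta$.*

*Proof.* Set $M:=L|\Omega|$, so that $F^L\le M$, and write $u=(u_1,\dots,u_k)$. Let $\mathbb D$ be the set of dyadic rationals. For any $\varepsilon\in(0,\eta]$ we can find cubes with $|\Omega\setminus T|\le\varepsilon$ and functions $p_i$ with $d(u_i,p_i)\le\varepsilon$ that are constant on each $T_h$, vanish outside $T$, and take values in $\mathbb D^m$. We fix $\varepsilon$ in each case below.

*Step 1: model (NI).* By (H1), the function $s\mapsto F(\sqrt s\,u_i)$ has a supporting line at $s=1$. Its slope and intercept are non-negative, since $F\ge0$. So there are $\sigma_i,c_i\ge0$ with

$$F(u_i)=\sigma_i^2+c_i,\qquad F(tu_i)\le t^2\sigma_i^2+c_i\quad\text{for all }t\ge0 .$$

By induction, (H2) gives $F(\sum_i\sqrt{\theta_i}\,v_i)\le\sum_iF(v_i)$ whenever $\theta_i>0$ and $\sum_i\theta_i=1$. Let $\lambda\in[0,\infty)^k$. Apply this to $v_i=\lambda_iu_i/\sqrt{\theta_i}$, using only the indices with $\lambda_i>0$, and take the infimum over $\theta$. We obtain

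$$F(\lambda\cdot u)\le(\sigma\cdot\lambda)^2+\sum_{i:\,\lambda_i>0}c_i ,\tag{6.1}$$

with equality at $\lambda=e_i$. The right-hand side is the energy of one spring and $k$ breakable links, and we now build it.

Let $R:=\sqrt{M/\eta}$, and choose $\varepsilon$ with $Lk(R+1)\varepsilon\le\eta/2$. Take the frame of Lemma 6.1 with $\Theta=\{\sigma,e_1,\dots,e_k\}$. Add $k$ contacts imposing $\lambda_i\ge0$. Add brittle bars so that the energy is

$$\Psi(\lambda):=\min\{(\sigma\cdot\lambda)^2,M\}+\sum_i\min\{a\lambda_i^2,c_i\}+\sum_i\min\{\eta\lambda_i^2,M\},$$

omitting the bars with $c_i=0$. Here $a$ is so large that $L\sum_id(\sqrt{c_i/a}\,p_i,0)\le\eta/2$. The motions with $\lambda=e_i$ have non-negative elongations and satisfy (b).

For (a), take $\hat u:=r_0+\lambda\cdot p$. We may assume $\Psi(\lambda)<M$. Then all $\lambda_i\le R$, and the first term of $\Psi$ is $(\sigma\cdot\lambda)^2$. Obtain $\lambda'$ from $\lambda$ by setting to zero the coordinates with $a\lambda_i^2<c_i$. By (6.1), $F(\lambda'\cdot u)\le\Psi(\lambda)$. Therefore

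$$F^L(\hat u)\le F(\lambda'\cdot u)+L\,d(\lambda'\cdot u,\lambda'\cdot p)+L\,d(\lambda'\cdot p,\lambda\cdot p)\le\Psi(\lambda)+\eta .$$

*Step 2: a separation argument for (LE) and (AP).* Take $\varepsilon:=\eta/(L+2)$ and $c_i:=F(u_i)+L\varepsilon$.

- In (LE), let $\mathcal X$ be the space of linear maps $\omega:\mathbb R^k\to\mathbb R$, and let $I:=\{e_1,\dots,e_k\}$.
- In (AP), let $\mathcal X$ be the space of all maps $\omega:\mathbb D^k\to\mathbb R$ with $\omega(0)=0$, and let $I:=\mathbb D^k\setminus\{0\}$.

Choose $\kappa_s>0$ with $\sum_{s\in I}\kappa_s|s|^2\le\min\{\varepsilon,M\}$, and set

$$X:=\{\omega\in\mathcal X:\kappa_s\,\omega(s)^2\le M\text{ for all }s\in I\}.$$

With pointwise convergence, $X$ is compact and metrisable. It contains the projections $\pi_i(s):=s_i$, and the function $G(\omega):=F^L(\omega(p))$ is continuous on it. Let $\mathcal C$ be the convex cone of finite sums of the functions

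$$\omega\mapsto\min\{a(\omega(s)-\omega(t))^2,b\},\qquad a,b\ge0,\quad s,t\in\mathbb D^k .$$

We claim that some $\Psi\in\mathcal C$ satisfies

$$\Psi>G-\varepsilon\ \text{ on }X,\qquad\Psi(\pi_i)<c_i+\varepsilon\ \text{ for all }i.\tag{6.2}$$

Suppose not. Then, in $C(X)\times\mathbb R^k$, the cone $\{(\Psi,(\Psi(\pi_i))_i):\Psi\in\mathcal C\}$ does not meet the open convex set

$$O:=\{(\phi,y):\phi>G-\varepsilon,\ y_i<c_i+\varepsilon\text{ for all }i\}.$$

By the Hahn–Banach and Riesz theorems, there are a finite signed measure $\mu$ on $X$ and $w\in\mathbb R^k$ such that $\int\phi\,d\mu-w\cdot y$ is non-positive on the cone and positive on $O$. The set $O$ is stable under increasing $\phi$ and decreasing $y$, so $\mu\ge0$ and all $w_i\ge0$. Since $(G,c)\in O$, we have

$$\int_XG\,d\mu>\sum_iw_ic_i,\qquad\int_X\Psi\,d\mu\le\sum_iw_i\Psi(\pi_i)\quad\text{for all }\Psi\in\mathcal C.\tag{6.3}$$

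Letting $b\to\infty$ or $a\to\infty$ in the second inequality shows that $\Phi_\omega:=\omega$ satisfies (3.1) on $\mathbb D^k$. For $s\in\mathbb R^k$ define

$$\Phi_\omega(s):=\lim_{j\to\infty}\omega\big(2^{-j}\lfloor2^js\rfloor\big)$$

if the limit exists in $\mathbb R$, and $\Phi_\omega(s):=0$ otherwise; the integer part is taken coordinatewise. For each $s$ the increments are summable in $L^2(\mu)$, so the limit exists a.e. Equal coordinates have equal approximations, so Fatou's lemma gives (3.1) on all of $\mathbb R^k$.

Thus $\Phi$ is a $w$-contraction. It agrees with $\omega$ on $\mathbb D^k$, and it is linear in (LE). By (3.2) and (4.2),

$$\int_XG\,d\mu\le\int_X\Big(F(\Phi_\omega(u))+L\,d(\Phi_\omega(u),\Phi_\omega(p))\Big)d\mu\le\sum_iw_ic_i .$$

This contradicts (6.3), and the claim is proved.

*Step 3: the frames for (LE) and (AP).* In (LE), let $I_0:=I$. In (AP), let $I_0$ be the finite set of non-zero points that occur in $\Psi$ or as values of $p$. Put

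$$\Psi'(\omega):=\Psi(\omega)+\sum_{s\in I_0}\min\{\kappa_s\omega(s)^2,M\}.$$

Then $\Psi'(\pi_i)\le F(u_i)+\eta$. Moreover, $\Psi'\ge G-\eta$ on all of $\mathcal X$. Indeed, either $\Psi'(\omega)\ge M\ge G(\omega)$, or $\omega$ agrees on $I_0$ with an element of $X$, and then (6.2) applies.

In (LE), write $\omega(s)=\lambda\cdot s$. Lemma 6.1, with one brittle bar for each non-zero term of $\Psi'$, gives a frame with energy $\Psi'$.

In (AP), take one body for each $s\in I_0\cup\{0\}$, and one brittle bar for each non-zero term of $\Psi'$. Attach the body $h$ by a rigid bar to the body labelled by $p|_{T_h}$. The energy is then $\Psi'(\omega)$, where $\omega(s):=r_s-r_0$ on $I_0$ and $\omega:=0$ elsewhere.

In both cases (a) holds with $\hat u:=r_0+\omega(p)$, and (b) holds for the motions corresponding to $\pi_i$. ∎

*Proof of Theorems 3.1 and 3.3.* Only the implication 3 ⇒ 2 remains. Choose $(u_i)_{i\ge1}$ so that the points $(u_i,F(u_i))$ are dense in the graph of $F$ over $\{F<\infty\}$.

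For each $k$, apply Proposition 6.2 to $u_1,\dots,u_k$, with $L=k$ and $\eta=1/(2k(k+1))$. Then apply Proposition 5.2 to the resulting frame, with $M=k|\Omega|$ and the same $\eta$. Let $H_k$ be the two-phase energy obtained.

If $H_k(u)\le M$, the two statements (a) give $\hat u$ with $d(u,\hat u)\le2\eta$ and $F^k(\hat u)\le H_k(u)+2\eta$. Hence $F^k(u)\le H_k(u)+1/k$. If $H_k(u)>M$, this inequality is trivial. So (3.3) holds. Consequently, if $v_k\to u$, then $\liminf_kH_k(v_k)\ge F^L(u)$ for every $L$. Letting $L\to\infty$ proves the lower bound.

For $i\le k$, the two statements (b) give $v_{i,k}$ with $d(v_{i,k},u_i)\le2\eta$ and $H_k(v_{i,k})\le F(u_i)+2\eta$. So the upper Γ-limit of $(H_k)$ is at most $F$ at each $u_i$. It is lower semicontinuous, so by density it is at most $F$ everywhere. ∎

## 7. Identification of the attainable surface and volume integrands

Let $E$ be a local energy (4.3) whose densities $f(\Xi)$ and $g(z,\nu)$ do not depend on $x$. Let $\overline E$ be its lower semicontinuous envelope. We call $(f,g)$ *stable* if $\overline E=E$ on affine maps and on the pure jumps $z\chi_{\{x\cdot\nu>c\}}$. This holds in particular when $E$ is lower semicontinuous on $\mathcal V$. In model (AP) we assume $n\ge3$.

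**Theorem 7.1.**

*(i) Suppose that $f$ and all $g(\cdot,\nu)$ satisfy (H1) and (H2) in model (NI), or (H3) in models (LE) and (AP). Then $\overline E$ is attainable.*

*(ii) Let $(f,g)$ be stable. In model (NI), $\overline E$ is attainable if and only if $f$ satisfies (H1) and (H2), and*

$$s\mapsto g(\sqrt s\,z,\nu)\ \text{ is concave for all }z,\nu.\tag{7.1}$$

*For convex $f$, condition (H2) can be omitted.*

*(iii) Let $(f,g)$ be stable. In models (LE) and (AP), $\overline E$ is attainable if and only if $f$ satisfies (H3), $g$ is even in $z$, and (7.1) holds. If $f$ is a function of a non-negative quadratic form, (H3) is equivalent to (H1).*

*Proof.* Part (i) follows from Proposition 4.3, applied to the constant sequence $E$, and from Theorems 3.1 and 3.3.

For necessity in (ii) and (iii), restrict $\overline E$ to linear maps and to pure jumps across a fixed hyperplane meeting $\Omega$, and use Lemma 4.2(d).

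For sufficiency, we show that stability makes $g(\cdot,\nu)$ subadditive. Let $h(c):=\mathcal H^{n-1}(\Omega\cap\{x\cdot\nu=c\})$. Choose a Lebesgue point $c$ of $h$ with $h(c)>0$, and a sequence $c_j\to c$ with $c_j\ne c$ and $h(c_j)\to h(c)$. The functions $z\chi_{\{x\cdot\nu>c\}}+z'\chi_{\{x\cdot\nu>c_j\}}$ converge to a pure jump of amplitude $z+z'$. Hence $g(z+z',\nu)\le g(z,\nu)+g(z',\nu)$. Now Lemma 4.2(b) and part (i) apply.

The last assertions of (ii) and (iii) follow from Lemma 4.2(a),(c),(d). ∎

**Corollary 7.2.** *The lower semicontinuous envelopes of the following energies are Γ-limits of two-phase brittle composites.*

1. *Cohesive fracture, in all three models: $f=W$ and $g=\varphi(|z|)$, for any concave $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$.*
2. *Power laws and brittle damage, in all three models: $f=|\Xi|^p$ with $1\le p\le2$, or $f=\min\{W_1,W_0+\kappa\}$ with quadratic forms $0\le W_0\le W_1$ and $\kappa>0$. Here $g$ is as in 1, or $g=+\infty$ for $z\ne0$.*
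3. *Hencky plasticity, in model (NI): for any closed convex set $K\subset\mathbb M$ containing $0$, with support function $h_K$,*

$$f(\Xi)=\inf_{\Pi\in\mathbb M}\{W(\Xi-\Pi)+h_K(\Pi)\},\qquad g(z,\nu)=h_K(z\odot\nu).$$

*Proof.* Items 1 and 2 follow from Theorem 7.1(i) and Lemma 4.2(a). For the damage density, write it as $W_0+\min\{W_1-W_0,\kappa\}$ and note that (H1)–(H3) are preserved by sums.

In item 3 both densities are convex, and $g$ is positively $1$-homogeneous in $z$. Moreover $f(\sqrt s\,\Xi)=\inf_\Pi\{sW(\Xi-\Pi)+\sqrt s\,h_K(\Pi)\}$ is concave in $s$. Lemma 4.2(c) applies. ∎

Item 3 covers the von Mises, Tresca, Drucker–Prager and Mohr–Coulomb criteria, as well as no-tension materials. In the other direction, (H1) excludes every stiffening response: no functional with $F(2u)>4F(u)$ for some $u$ is a limit of brittle energies.

**Remark 7.3.** By Lemma 4.2(d), the closure in model (LE) is contained in the closure in model (NI). The inclusion is strict, even among even functionals. Let $\|\cdot\|$ be the operator norm, and let $F(u)=\int_\Omega\|e(u)\|^2dx$ on $H^1(\Omega;\mathbb R^n)$, with $F=+\infty$ elsewhere. This functional is convex and $2$-homogeneous, and it satisfies (H0) by Korn's inequality. It is therefore attainable in (NI). For a $2$-homogeneous functional, applying (4.1) to $(u,v)$ and to $(u+v,u-v)$ gives the parallelogram identity, which $F$ violates. So $F$ is not attainable in (LE).
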